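\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ve}{\mathbf{v}}
\newcommand{\we}{\mathbf{w}}
\newcommand{\je}{\mathbf{j}}
\newcommand{\no}{\mathbf{n}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ph}{\boldsymbol{\phi}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{Cox's Law for Moving Contact Lines as a Sharp Interface Limit of a Diffuse Interface Model}
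\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a Navier--Stokes/Cahn--Hilliard model for two fluids of different densities and viscosities, whose interface slides steadily along the no-slip walls of a planar channel. The interface thickness $\eps$ and the mobility $m=\eps^\alpha$, $0<\alpha<1$, tend to zero together. We prove that the interface converges to a circular arc whose contact angles are given by Cox's law, with $\sqrt m$ in the role of the slip length. The logarithmic bending of the interface near the walls is obtained with an error estimate. Steady solutions with an interface of bounded slope exist for wall speeds below an explicit threshold of order $1/|\log\eps|$, and they do not exist above it. In particular the limit depends on the exponent $\alpha$.
\end{abstract}

{\small\noindent
{\bf Mathematics Subject Classification (2020):} Primary: 76D45; Secondary: 35Q35, 35R35, 35B25, 76T06.\\
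{\bf Key words:} Two-phase flow, diffuse interface model, sharp interface limit, moving contact line, Cox--Voinov law}

\section{Introduction}

In the classical model of two viscous fluids, the line where the interface meets a no-slip wall cannot move: the viscous dissipation in a moving wedge diverges logarithmically, as observed by Huh and Scriven~\cite{HS}. Diffuse interface models are widely used for wetting problems because diffusion lets the contact line move without slip. One therefore wants to know which law these models impose on the contact line when the interface thickness and the mobility are small. Formal asymptotics and computations suggest an answer. The purpose of this paper is to prove it for steady flows.

We work with the model of Abels, Garcke, and Gr\"un~\cite{AGG} in the box $\Omega=(-L,L)\times(0,1)$, with coordinates $(x,y)$, in a frame in which the interface is at rest:
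\begin{alignat}{2}
\Div(\ve\otimes\je)-\Div(2\nu(c)D\ve)+\nabla p&=\mu\nabla c,\qquad \Div\ve=0&\quad&\text{in }\Omega,\label{eq:1}\\
\ve\cdot\nabla c&=m\Delta\mu&&\text{in }\Omega,\label{eq:2}\\
\mu&=\eps^{-1}f'(c)-\eps\Delta c&&\text{in }\Omega,\label{eq:3}\\
\ve=\ve^b,\qquad\partial_nc=\partial_n\mu&=0&&\text{on }\partial\Omega.\label{eq:4}
\end{alignat}
Here $c$ is the order parameter, $\mu$ the chemical potential, $\eps>0$ the interface thickness, and $m>0$ the mobility. The mass flux is $\je=\rho(c)\ve-\rho'm\nabla\mu$ with an affine density $\rho$. We take $f(c)=\frac12(1-c^2)^2$, so that the optimal profile is $\tanh$ and the surface tension is $\sigma=\frac43$. The boundary datum $\ve^b$ describes walls $y=0$ and $y=1$ that slide with speeds $U_0$ and $U_1$. The case $U_0=U_1$ is a meniscus pushed through a channel, and $U_0=-U_1$ is Couette flow. The Neumann condition for $c$ fixes the microscopic contact angle at $\pi/2$.

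For the time-dependent system with walls at rest, Abels and Lengeler~\cite{AL} asked for which mobilities $m=m_\eps$ the sharp interface limit is correct. Following Chen~\cite{Chen}, they proved convergence to varifold solutions for $m=\eps^\alpha$ with $0\le\alpha<1$, and they gave a counterexample for $\alpha>3$. For $0<\alpha<1$ their limit problem does not contain $\alpha$, and it gives no law for the contact line. Stronger convergence results for related systems, such as \cite{AFM,AM}, concern interfaces that stay away from the boundary.

The expected law goes back to Voinov~\cite{Voinov} and, for two fluids, to Cox~\cite{Cox}. They found by matched asymptotics that the angle $\vartheta$ of the interface at distance $s$ from a wall of speed $U$ satisfies
\begin{equation}\label{eq:Cox}
g(\vartheta(s))\approx g(\vartheta(0))+\frac U\sigma\log\frac s\ell,
\end{equation}
where $g$ is an explicit function and $\ell$ is a microscopic length. Jacqmin~\cite{Jacqmin} and Yue, Zhou, and Feng~\cite{YZF} argued, formally and numerically, that the Cahn--Hilliard model obeys \eqref{eq:Cox} with $\ell\sim\sqrt m$. The dependence on the mobility is also visible in the computations of \cite{DSDB}. Laws of this kind have been proved in the lubrication approximation, that is, for thin-film equations, by Giacomelli and Otto~\cite{GO}, Giacomelli, Gnann, and Otto~\cite{GGO}, Delgadino and Mellet~\cite{DM}, and Gnann and Wisse~\cite{GW}. For the Stokes equations with a fixed slip length, stability near equilibrium is known, see Guo and Tice~\cite{GT}. We know of no proof of \eqref{eq:Cox} for the Stokes or Navier--Stokes equations, with either a sharp or a diffuse interface.

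We prove \eqref{eq:Cox} for \eqref{eq:1}--\eqref{eq:4}, for arbitrary positive viscosities and densities and for angles in the whole range $(0,\pi)$. Let $m=\eps^\alpha$ with $0<\alpha<1$, and let $U_j|\log\eps|\to u_j$. Then the interface of every solution with a single transition layer of bounded slope converges to the circular arc whose contact angles $\theta_0,\theta_1$ satisfy
\[
g(\theta_j)=\frac{\alpha\,u_j}{2\sigma},\qquad j=0,1 .
\]
Such solutions exist if both right-hand sides lie in the bounded interval $(g(0),g(\pi))$. They do not exist if one of them lies outside this interval. So in the presence of moving contact lines, different mobility exponents give different sharp interface limits. The results are restricted to steady planar flows, and we do not treat $\alpha\ge1$.

The proof uses no asymptotic expansion near the contact point. We first show that the diffuse solution solves a Navier--Stokes/Mullins--Sekerka problem up to an error that is a power of $\eps$. We then compare it, in the norm given by the dissipation, with a wedge flow whose opening angle follows the unknown interface. The resulting balance between dissipation and capillary work on each length scale is the one used heuristically by de Gennes~\cite{dG}. Existence follows from these a priori estimates by a degree argument.

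Section~\ref{sec:2} collects notation and the properties of the wedge flow. In Section~\ref{sec:3} we prove Cox's law. Section~\ref{sec:4} contains the existence theorem and the passage to the limit.

\section{Notation and Preliminaries}\label{sec:2}

We write $\|\cdot\|$ for the norm of $L^2(\Omega)$, $\VV$ for the space of divergence free fields in $H^1_0(\Omega)^2$, $\langle X\rangle=(1+|X|^2)^{1/2}$, and $\log_+=\max(\log,0)$. Throughout,
\[
\Lambda=\log(1/\sqrt m),\qquad U=\max(|U_0|,|U_1|).
\]

Let $\gamma\colon[0,1]\to\R$ be Lipschitz, with graph $\Gamma=\{x=\gamma(y)\}$. We set $\Omega^\pm=\{\pm(x-\gamma(y))>0\}$ and $\chi=\pm1$ in $\Omega^\pm$. The signed distance to $\Gamma$, positive in $\Omega^+$, is $d_\gamma$. Further,
\[
\no=(1,-\gamma'),\qquad q=\frac{\gamma'}{\sqrt{1+\gamma'^2}},\qquad\int_\Gamma h=\int_0^1h(\gamma(y),y)\,dy .
\]
The angles of $\Gamma$ at distance $s$ from the two walls, measured in $\Omega^+$, are
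\[
\vartheta_0(s)=\arccos q(s),\qquad\vartheta_1(s)=\arccos(-q(1-s)).
\]
In the rest of this section $|\gamma|\le L-2$, and constants depend only on $L$ and the Lipschitz constant of $\gamma$. Let $r$ be the distance to the nearer endpoint of $\Gamma$. The Poincar\'e and trace inequalities on dyadic half annuli give
\begin{equation}\label{eq:Hardy}
\int_\Omega\frac{|\ph|^2}{r^2}+\int_\Gamma\frac{|\ph|^2}r\le C\|\nabla\ph\|^2\qquad\text{for }\ph\in H^1_0(\Omega)^2.
\end{equation}

We denote by $[\,\cdot\,]_I$ the $H^{1/2}$-seminorm on an interval $I$, and we put $\HH=H^{1/2}_{00}(0,1)$. Then $\|\eta\|_\HH^2$ is equivalent to $\sum_kk\eta_k^2$, where $\eta_k$ are the sine coefficients. It is also equivalent to
\begin{equation}\label{eq:Whitney}
\sum_I\big(|I|^{-1}\|\eta\|_{L^2(I)}^2+[\eta]_I^2\big),
\end{equation}
where $I$ runs through $(\frac14,\frac34)$, the intervals $(2^{-k-2},2^{-k})$, $k\ge1$, and their mirror images. For $h\in L^2(0,1)$ let
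\[
|h|_*=\sup\Big\{\int_0^1h\eta:\ \|\eta\|_\HH\le1,\ \int_0^1\eta=0\Big\}.
\]
Functions in $H^1(\Omega)$ are identified with their traces on $\Gamma$ where appropriate.

\begin{lem}\label{lem:dual}
\begin{enumerate}
\item For $\eta\in\HH$ with mean zero there is $\ph\in\VV$ with $\ph=\eta\ee_1$ on $\Gamma$ and $\|\nabla\ph\|\le C\|\eta\|_\HH$.
\item For $h\in L^2(0,1)$ there is $h_0\in\R$ with $\|h-h_0\|_{\HH'}\le|h|_*$. The function $Q(y)=\int_0^y(h-h_0)$ satisfies $[Q]_{(0,1)}\le C|h|_*$.
\item If moreover $h\in H^1(\Omega)$ and $0<m\le\frac14$, then
\[
\|h-h_0\|_{L^2(0,1)}\le C(|h|_*+\|\nabla h\|),\qquad\|Q\|_\infty\le C\sqrt\Lambda\,(|h|_*+\sqrt m\|\nabla h\|).
\]
\end{enumerate}
\end{lem}
\begin{proof}
Extend $\eta$ to $\tilde\eta\in H^1_0((-1,1)\times(0,1))$ and consider $\tilde\eta(x-\gamma(y),y)\ee_1$. Its divergence has mean zero on each of the sets $\{0<\pm(x-\gamma(y))<1\}$. These are bi-Lipschitz images of a square, so the divergence can be removed by $H^1_0$-fields with uniform bounds~\cite{ADM}. This proves 1.

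The constant $h_0$ is given by the Hahn--Banach theorem. Testing with $\sin k\pi y$ shows that the cosine coefficients of $Q$ satisfy $\sum kQ_k^2\le C|h|_*^2$, which proves 2. The first bound in 3 follows from the trace and Poincar\'e inequalities, after testing $h-h_0$ with a fixed bump function. It controls $\sum k^2Q_k^2$. The second bound follows by splitting $\sum_{k\ge1}|Q_k|$ at $k=1/m$.
\end{proof}

Next we recall the wedge flow of \cite{HS} in variational form. Let $\nu_\pm>0$ and $\Theta\in(0,\pi)$. Put $\nu_\Theta=\nu_+$ on $(0,\Theta)$ and $\nu_\Theta=\nu_-$ on $(\Theta,\pi)$. Let $G=G(\cdot,\Theta)$ be the minimizer in
\[
W(\Theta)=\min\Big\{\int_0^\pi\nu_\Theta(G''+G)^2\,d\varphi:\ G-\sin\in H^2_0(0,\pi),\ G(\Theta)=0\Big\}.
\]
The Euler--Lagrange equation says that $k=\nu_\Theta(G''+G)$ is continuous and that $k''+k=J\delta_\Theta$, where $J=k'(\Theta+)-k'(\Theta-)$. Testing with $G-\sin$ gives
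\begin{equation}\label{eq:J}
W(\Theta)=-J\sin\Theta .
\end{equation}
On each side of $\Theta$, the function $G$ is a combination of $\sin\varphi$, $\cos\varphi$, $\varphi\sin\varphi$, and $\varphi\cos\varphi$. The coefficients solve a nonsingular linear system and are smooth in $\Theta$. Since $G(\Theta,\Theta)=0$ and $\partial_\varphi G$ is continuous, $G$ is locally $W^{2,\infty}$ as a function of $(\varphi,\Theta)$.

In polar coordinates, the stream function $rG(\varphi)$ gives the velocity $(\partial_y,-\partial_x)(rG)=G'\ee_r-G\ee_\varphi$. It equals $\ee_1$ on the wall and is tangent to the ray $\varphi=\Theta$. Its viscous stress is the trace free part of $r^{-1}T^\pm$, where
\begin{equation}\label{eq:T}
T^\pm(\varphi,\Theta)=k'\,I+k\,(\ee_r\otimes\ee_\varphi+\ee_\varphi\otimes\ee_r)
\end{equation}
and the sign $+$ refers to $\varphi<\Theta$. We extend both $T^+$ and $T^-$ analytically to all $\varphi$. Then $\Div(r^{-1}T^\pm)=0$ for fixed $\Theta$, and $T^--T^+=JI$ at $\varphi=\Theta$.

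The function $W$ is smooth and positive. It tends to infinity at $0$ and $\pi$, because $(G-\sin)(\Theta)=-\sin\Theta$. Hence
\[
g(\theta)=\int_{\pi/2}^\theta\frac{\sin\Theta}{W(\Theta)}\,d\Theta
\]
is strictly increasing on $[0,\pi]$ and has finite values $g(0)<0<g(\pi)$. Solving the linear system shows that this is Cox's function. With $s=\sin\Theta$ and $\bar\Theta=\pi-\Theta$,
\[
W=\frac{2s^2\big[\nu_-^2(\Theta^2-s^2)+2\nu_+\nu_-(\Theta\bar\Theta+s^2)+\nu_+^2(\bar\Theta^2-s^2)\big]}{\nu_-(\Theta^2-s^2)(\bar\Theta+s\cos\Theta)+\nu_+(\bar\Theta^2-s^2)(\Theta-s\cos\Theta)} .
\]
We will not need this formula.

Finally, we use the following standard property of the Leray--Schauder degree, see e.g.\ \cite{IV,Rabier}. Let $S$ be a linear isometric involution of a Banach space $\XX$, with fixed space $\XX^S$. Let $\OO\subset\XX$ be bounded, open, and $S$-invariant. If $\Phi\colon\overline\OO\to\XX$ is compact, commutes with $S$, and has no fixed point on $\partial\OO$, then
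\begin{equation}\label{eq:mod2}
\deg(I-\Phi,\OO)\equiv\deg(I-\Phi|_{\XX^S},\OO\cap\XX^S)\pmod2 .
\end{equation}

\section{Sharp Interface Limit}\label{sec:3}

\begin{assumption}\label{ass}
We fix $\beta\in(0,1)$, a slope bound $M\ge1$, and $L\ge M+5$. Moreover:
\begin{itemize}
\item $\rho$ is affine with $\rho(\pm1)>0$. The viscosity $\nu\colon\R\to\R$ is Lipschitz and lies between two positive constants, and $\nu_\pm=\nu(\pm1)$.
\item $\ve^b=(\partial_y,-\partial_x)\Psi^b$ with
$\Psi^b=b(x)\big[U_0\,y\,\zeta(y)+U_1(y-1)\zeta(1-y)\big]$.
Here $b\in C_0^\infty(-L,L)$ equals $1$ on $[-L+1,L-1]$, and $\zeta$ is smooth, equals $1$ on $[0,\frac14]$, and vanishes on $[\frac12,1]$.
\item $0<\eps^{1-\beta}\le m$.
\end{itemize}
Constants may depend on $\beta,M,L,\rho,\nu,b,\zeta$, but not on $\eps,m,U_0,U_1$.
\end{assumption}

Thus $\ve^b=U_jb(x)\ee_1$ on the wall $y=j$, and $\ve^b=0$ on the two ends of the box.

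\begin{defn}\label{def:sol}
A \emph{solution} of \eqref{eq:1}--\eqref{eq:4} is a triple $\ve\in\ve^b+\VV$, $\mu\in H^1(\Omega)$, $c\in H^2(\Omega)$ with $\int_\Omega c=0$, such that \eqref{eq:3} and $\partial_nc=0$ hold and
\begin{align}
\int_\Omega2\nu(c)D\ve:D\ph-\ve\otimes\je:\nabla\ph&=-\int_\Omega c\,\ph\cdot\nabla\mu&&\text{for all }\ph\in\VV,\label{eq:w1}\\
m\int_\Omega\nabla\mu\cdot\nabla\psi&=\int_\Omega c\,\ve\cdot\nabla\psi&&\text{for all }\psi\in H^1(\Omega).\label{eq:w2}
\end{align}
Let $\mathcal T$ be the compact set of all functions $\tanh(d_{\gamma_0}/\eps)$, where $\gamma_0\colon[0,1]\to[-L,L]$ has Lipschitz constant at most $M$. We call $c$ a \emph{$\delta$-layer} if its distance from $\mathcal T$ in $C(\overline\Omega)$ is at most $\delta$.
\end{defn}

\begin{thm}\label{thm:main}
There are $\delta,U_*,m_*,C>0$ with the following property. Let $m\le m_*$ and $U\le U_*$, and let $(\ve,\mu,c)$ be a solution such that $c$ is a $\delta$-layer. Then:
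\begin{enumerate}
\item The set $\{c=0\}$ is the graph of some $\gamma\in C^1([0,1])$ with $|\gamma'|\le M+1$, and
\[
\|c-\tanh(d_\gamma/\eps)\|_\infty\le C\sqrt\eps,\qquad\|\ve\|_{H^1}^2+m\|\nabla\mu\|^2\le CU .
\]
\item For $j=0,1$ and $0\le s\le1/\Lambda$,
\begin{equation}\label{eq:inner}
\Big|g(\vartheta_j(s))-\frac{U_j}\sigma\log_+\frac s{\sqrt m}\Big|\le C\Lambda^{-1/4}.
\end{equation}
\item There are angles $\theta_j$ with $|\cot\theta_j|\le M+2$ and $g(\theta_j)=U_j\Lambda/\sigma$. For $1/\Lambda\le y\le1-1/\Lambda$,
\begin{equation}\label{eq:outer}
\big|q(y)-(1-y)\cos\theta_0+y\cos\theta_1\big|\le C\Lambda^{-1/4}.
\end{equation}
\end{enumerate}
\end{thm}

Since $q'$ is the curvature of $\Gamma$, estimate \eqref{eq:outer} says that $\Gamma$ is close to the circular arc with contact angles $\theta_0$ and $\theta_1$.

\subsection{Reduction to a Sharp Interface Problem}

Let $c$ be a $\delta$-layer of a solution, close to $\tanh(d_{\gamma_0}/\eps)$. For small $\delta$ and $\eps$, the condition $\int c=0$ forces $|\gamma_0|\le M+1$. We extend $c$ and $\mu$ to $\R^2$ by even reflections and put $u(X)=c(\eps X)$ and $h(X)=\eps\mu(\eps X)$. Then
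\[
\Delta u=f'(u)-h\quad\text{in }\R^2 .
\]
We set $\kappa=\eps+\sup_X\|h\|_{L^4(B_1(X))}$ and $\mathcal S=\{|X_1|\le L/\eps\}$.

\begin{lem}\label{lem:flat}
There are $\delta_0,C>0$ such that the following holds if $\delta,\kappa\le\delta_0$. The zero set of $c$ in $\overline\Omega$ is a $C^1$ graph $x=\gamma(y)$ with $|\gamma|\le M+2$, $|\gamma'|\le M+1$, and $\gamma'(0)=\gamma'(1)=0$. Let $\Sigma=\{u=0\}\cap\mathcal S$, and for $Z\in\Sigma$ let $\ell_Z(X)=(X-Z)\cdot\nabla u(Z)/|\nabla u(Z)|$. Then, for $X\in\mathcal S$,
\begin{align}
\big||u|-1\big|+|\nabla u|&\le C\big(e^{-\dist(X,\Sigma)/2}+\kappa\big),\label{eq:bulk}\\
|u-\tanh\ell_Z|+|\nabla(u-\tanh\ell_Z)|&\le C\kappa\langle X-Z\rangle^2.\label{eq:near}
\end{align}
Moreover, $\|c-\tanh(d_\gamma/\eps)\|_\infty\le C\kappa$.
\end{lem}
\begin{proof}
If $-\Delta w+Vw=h$ in $B_R(X)$ with $R\ge1$ and $1\le V\le C$, then the maximum principle and interior estimates give
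\begin{equation}\label{eq:mp}
|w(X)|+|\nabla w(X)|\le C\Big(e^{-R/2}\sup_{B_R(X)}|w|+\kappa\Big).
\end{equation}
This applies, up to the sign of $h$, to the difference of $u$ and a solution of $\Delta u_0=f'(u_0)$, wherever both take values in $[0.8,2]$ or both take values in $[-2,-0.8]$.

\emph{Step 1.} Consider a sequence with $\delta,\kappa\to0$, translated so that the origin is a zero of $u$ in $\mathcal S$. A subsequence converges in $C^1_{loc}$ to a solution of $\Delta u=f'(u)$ of the form $u=\tanh d$. Here $d$ is the signed distance to a graph with Lipschitz constant at most $M$. Hence $d$ is smooth and $|\nabla d|=1$. The equation gives $\Delta d=0$, so $d$ is affine.

It follows that, for small $\delta_0$, we have $\partial_1u>0$ and $|\partial_2u|\le(M+1)\partial_1u$ on $\Sigma$. Therefore each horizontal line meets $\Sigma$ exactly once, and the assertions on $\gamma$ follow. It also follows that
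\[
\FF=\sup_{Z\in\Sigma}\ \sup_{X\in\R^2}\ \langle X-Z\rangle^{-3}|u(X)-\tanh\ell_Z(X)|
\]
tends to zero as $\delta,\kappa\to0$. Estimate \eqref{eq:bulk} is \eqref{eq:mp} for $w=u\mp1$.

\emph{Step 2.} Let $X\in\mathcal S$, and let $Z'$ be a nearest point on $\Sigma$, so that $\ell_{Z'}(X)=\pm|X-Z'|$. We claim that
\begin{equation}\label{eq:nearest}
|u(X)-\tanh\ell_{Z'}(X)|\le C(\FF+\kappa).
\end{equation}
For bounded $|X-Z'|$ this is the definition of $\FF$. For $|X-Z'|\ge\kappa^{-1/2}$ it follows from \eqref{eq:bulk}. In between we apply \eqref{eq:mp} with $R=|X-Z'|/2$ and $\sup|w|\le C\FF R^3$.

If $Z,Z''\in\Sigma$ have distance at most $1$, then $|\tanh\ell_Z-\tanh\ell_{Z''}|\le C\FF$ on $B_1(Z)$. Hence $|\ell_Z-\ell_{Z''}|\le C\FF\langle X-Z\rangle$ on $\R^2$. We sum this along $\Sigma$ from $Z$ to $Z'$, noting that $|Z-Z'|\le2|X-Z|$. With \eqref{eq:nearest} we get
\begin{equation}\label{eq:quad}
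|u(X)-\tanh\ell_Z(X)|\le C(\FF+\kappa)\langle X-Z\rangle^2 .
\end{equation}
For $X\notin\mathcal S$ this is trivial, because then $|X-Z|\ge\kappa^{-1/2}$.

\emph{Step 3.} It remains to prove $\FF\le C\kappa$. The lemma then follows from \eqref{eq:nearest}, \eqref{eq:quad}, and interior gradient estimates. Suppose that $\delta,\kappa\to0$ and $\kappa/\FF\to0$ along a sequence. By \eqref{eq:quad}, the quotient in the definition of $\FF$ exceeds $\FF/2$ at some pair $X,Z$ with $|X-Z|\le C$. After a rigid motion, $Z=0$ and $\ell_Z=X_1$. A subsequence of $(u-\tanh X_1)/\FF$ converges in $C^1_{loc}$ to some $w\not\equiv0$ with
\[
\Delta w=f''(\tanh X_1)w,\qquad|w|\le C\langle X\rangle^2,\qquad w(0)=\partial_2w(0)=0 .
\]
By \eqref{eq:mp} with $h=0$, the function $w$ and its derivatives decay exponentially in $X_1$, with polynomial bounds in $X_2$.

The operator $-\partial_1^2+f''(\tanh X_1)$ on $L^2(\R)$ is nonnegative. Its kernel is spanned by $\tanh'$, and $0$ is isolated in its spectrum. The component of $w(\cdot,X_2)$ along $\tanh'$ is therefore affine in $X_2$. The squared norm $n(X_2)$ of the orthogonal component satisfies $n''\ge c_0n$ with $c_0>0$ and grows at most polynomially, so $n=0$. Thus $w=(A+BX_2)\tanh'X_1$. The conditions at the origin give $w=0$, a contradiction.
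\end{proof}

We introduce the free energy and the capillary stress,
\[
E=\int_\Omega\frac\eps2|\nabla c|^2+\frac{f(c)}\eps,\qquad\mathbb S=\Big(\frac\eps2|\nabla c|^2+\frac{f(c)}\eps\Big)I-\eps\nabla c\otimes\nabla c .
\]
Then $\Div\mathbb S=\mu\nabla c$, and $\mathbb S$ has no tangential traction on $\partial\Omega$. By \eqref{eq:w2}, $m\nabla\mu$ is the gradient part of $c\ve$ in the Helmholtz decomposition. Hence $\je$ is divergence free, has vanishing normal trace, and satisfies $\|\je\|_{L^4}\le C\|\ve\|_{L^4}$.

\begin{lem}\label{lem:energy}
If $\delta$, $U$, and $m$ are small, then $\kappa\le\delta_0$ and
\[
\|\ve\|_{H^1}^2+m\|\nabla\mu\|^2\le CU,\qquad\|\mu\|_{H^1}\le Cm^{-1/2},\qquad\kappa\le C\eps^{1-\beta/4}m^{-1/2}.
\]
\end{lem}
\begin{proof}
Put $B=\|\nabla\mu\|$, and let $\bar\mu$ be the mean value of $\mu$. We test \eqref{eq:w1} with $\ve-\ve^b$ and \eqref{eq:w2} with $\mu$. The inertial term is bounded by $CU\|\ve\|_{H^1}^2$ and can be absorbed. Korn's inequality yields
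\begin{equation}\label{eq:en}
\|\ve\|_{H^1}^2+mB^2\le CU^2+C\Big|\int_\Omega c\,\ve^b\cdot\nabla\mu\Big|\le CU^2+CU\min(B,E).
\end{equation}
Here the bound by $E$ uses $\int c\,\ve^b\cdot\nabla\mu=\int\mathbb S:\nabla\ve^b$. In particular $B\le C/m$.

The embedding $H^1\subset L^{8/\beta}$ gives
\begin{equation}\label{eq:kappa}
\kappa\le C\big(\eps+\eps|\bar\mu|+\eps^{1-\beta/4}B\big).
\end{equation}
Integrating \eqref{eq:3} shows that $\eps|\bar\mu|\le C(\delta+\eps)$. Since $\eps/m\le\eps^\beta$, we conclude that $\kappa\le\delta_0$. By \eqref{eq:bulk},
\[
E\le C(1+\kappa^2/\eps)\le C\big(1+\eps\bar\mu^2+\eps^{1-\beta/2}B^2\big).
\]
As in \cite{Chen}, we control $\bar\mu$ by the first variation. We test $\Div\mathbb S=\mu\nabla c$ with $(L^2-x^2)\ee_1$ and use that $\int xc$ is bounded away from zero. This gives $|\bar\mu|\le C(E+B)$. The term $\eps\bar\mu^2\le C(\delta+\eps)|\bar\mu|$ can be absorbed, and $\eps^{1-\beta/2}B\le C$. Hence $|\bar\mu|\le C(1+B)$ and $E\le C(1+\eps^{\beta/2}mB^2)$. Now \eqref{eq:en} and \eqref{eq:kappa} imply the assertions.
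\end{proof}

\begin{defn}\label{def:approx}
Let $\gamma\in C^1([0,1])$ with $|\gamma|\le M+2$ and $|\gamma'|\le M+1$. Let $\mu\in H^1(\Omega)$ and $\ve\in\ve^b+\VV$ with $\|\ve\|_{H^1}\le1$. We call $(\ve,\mu,\gamma)$ a \emph{sharp solution with defect $\xi\ge0$} if there are
\begin{itemize}
\item a viscosity $\tilde\nu$ with the same bounds as $\nu$ and $\|\tilde\nu-\nu(\chi)\|\le\xi\sqrt m$,
\item a divergence free field $\je$ with $\|\je\|_{L^4}\le C\|\ve\|_{L^4}$,
\item a function $\tilde q\in H^1(0,1)$,
\end{itemize}
such that for all $\ph\in\VV$ and $\psi\in H^1(\Omega)$
\begin{gather}
\Big|\int_\Omega\big(2\tilde\nu D\ve:D\ph-\ve\otimes\je:\nabla\ph\big)-2\int_\Gamma\mu\,\ph\cdot\no\Big|\le\xi\|\nabla\ph\|,\label{eq:s1}\\
\Big|m\int_\Omega\nabla\mu\cdot\nabla\psi+2\int_\Gamma\psi\,\ve\cdot\no\Big|\le\xi\sqrt m\|\nabla\psi\|,\label{eq:s2}\\
\|\tilde q-q\|_\infty\le\xi\sqrt m,\qquad\|\sigma\tilde q'-2\mu\|_{L^2(0,1)}\le\xi .\label{eq:s3}
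\end{gather}
\end{defn}

For $\xi=0$ and $\je=\rho(\chi)\ve-\rho'm\nabla\mu$, these are the weak equations of the steady Navier--Stokes/Mullins--Sekerka system. The last one is the Gibbs--Thomson law.

\begin{lem}\label{lem:reduction}
Under the hypotheses of Lemma~\ref{lem:energy}, $(\ve,\mu,\gamma)$ is a sharp solution with defect $C\eps^{\beta/2}$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:energy}, $\kappa^2/\eps+\kappa/\sqrt m\le C\eps^{\beta/2}$ and $\kappa\le\sqrt\eps$. By \eqref{eq:bulk}, $\int|c-\chi|^2dx\le C\eps$ for every $y$. We also have $\int_0^1\sup_x|\psi|^2dy\le C\|\psi\|_{H^1}^2$ for all $\psi\in H^1(\Omega)$. Therefore
\[
\|(c-\chi)\psi\|\le C\sqrt\eps\,\|\psi\|_{H^1}.
\]
We take $\tilde\nu=\nu(c)$ and replace $c$ by $\chi$ on the right-hand sides of \eqref{eq:w1} and \eqref{eq:w2}. Integration by parts then gives \eqref{eq:s1} and \eqref{eq:s2}, because $\sqrt{\eps/m}\le\eps^{\beta/2}$.

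Let $\tilde\zeta=\zeta_*((x-\gamma(y))/\sqrt\eps)$, where $\zeta_*\in C_0^\infty(-2,2)$ equals $1$ on $[-1,1]$. Define
\[
\sigma\tilde q(y)=\int\tilde\zeta\,\mathbb S_{12}\,dx=-\eps\int\tilde\zeta\,\partial_xc\,\partial_yc\,dx .
\]
Let $Z$ be the point of $\Sigma$ at height $y/\eps$. For the profile $\tanh\ell_Z$ and without the cutoff, this integral equals $\sigma q(y)$. By \eqref{eq:bulk} and \eqref{eq:near},
\[
|\tilde q-q|\le C(\kappa+\kappa^2\eps^{-1/2})\le C\kappa .
\]
Moreover, $\Div\mathbb S=\mu\nabla c$ yields
\[
\sigma\tilde q'-2\mu(\gamma(y),y)=-\int(c-\chi)\,\partial_x(\tilde\zeta\mu)\,dx+\int\big(\mathbb S_{11}\partial_x\tilde\zeta+\mathbb S_{12}\partial_y\tilde\zeta\big)\,dx .
\]
On the support of $\nabla\tilde\zeta$ we have $|c-\chi|\le C\kappa$ and $|\mathbb S|\le C\kappa^2/\eps$. So the right-hand side is bounded in $L^2(0,1)$ by $C\sqrt\eps\|\mu\|_{H^1}+C\kappa^2/\eps\le C\eps^{\beta/2}$.
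\end{proof}

\subsection{Cox's Law for the Sharp Interface Problem}

The next result holds for any microscopic contact angles $\vartheta_j(0)$ compatible with the slope bound. For $\xi=0$ it is Cox's law for the Navier--Stokes/Mullins--Sekerka system.

\begin{prop}\label{prop:Cox}
Let $m$ be small and $U\le1$, and let $(\ve,\mu,\gamma)$ be a sharp solution with defect $\xi\le\Lambda^{-3/4}$. Then $U\Lambda\le C$, and for $0\le s\le1/\Lambda$ and $j=0,1$,
\[
g(\vartheta_j(s))=g(\vartheta_j(0))+\frac{U_j}\sigma\log_+\frac s{\sqrt m}+O(\Lambda^{-1/4}).
\]
On $[1/\Lambda,1-1/\Lambda]$, the function $q$ differs from an affine function by $O(\Lambda^{-1/4})$.
\end{prop}
\begin{proof}
We describe all constructions at the lower endpoint of $\Gamma$, using polar coordinates $(r,\varphi)$ centered there. At the upper endpoint we use the reflection $y\mapsto1-y$, which preserves the hypotheses and exchanges the indices $j=0,1$.

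\emph{Step 1: The slope varies slowly on most scales.} By \eqref{eq:s1} and Lemma~\ref{lem:dual}.1 we have $|\mu|_*\le C$. By \eqref{eq:s3} and Lemma~\ref{lem:dual}.2, $\tilde q$ is the sum of an affine function and a function with bounded $H^{1/2}$-seminorm. As $\tilde q$ is bounded, $[\tilde q]_{(0,1)}\le C$. Hence $P=\tilde q/\sqrt{1-\tilde q^2}$ satisfies
\[
\|P\|_\infty+[P]_{(0,1)}\le C,\qquad\|P-\gamma'\|_\infty\le C\xi\sqrt m .
\]
For $0<r\le1$ define $\omega(r)\geq 0$ by
\[
\omega(r)^2=\frac1{r^2}\int_0^r\!\!\int_0^r|P(s)-P(s')|^2\,ds\,ds'+\xi^2m .
\]
Then $\omega\le C$, and $\omega(r)\le2\omega(r')$ for $r\le r'\le2r$. Fubini's theorem and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:omega}
\int_{\sqrt m}^1\omega^2\,\frac{dr}r\le C,\qquad\int_{\sqrt m}^1\omega\,\frac{dr}r\le C\sqrt\Lambda .
\end{equation}

Fix a nonnegative $\varrho\in C_0^\infty(\frac12,1)$ with integral one, and define the averaged angle $\Theta(r)$ by $\cot\Theta(r)=\int\varrho(t)P(rt)\,dt$. It stays in a compact subset of $(0,\pi)$, and
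\begin{equation}\label{eq:Theta}
|r\Theta'|+|r^2\Theta''|\le C\omega(r).
\end{equation}
If $y\le r\le Cy$, then $|(\gamma(y)-\gamma(0))/y-\cot\Theta(r)|\le C\omega(r)$, since both terms are averages of $P$ up to an error $C\xi\sqrt m$. Consequently
\begin{equation}\label{eq:sliver}
|\varphi-\Theta(r)|\le C\omega(r)
\end{equation}
holds on $\Gamma$. It also holds at every point that lies on different sides of $\Gamma$ and of the curve $\varphi=\Theta(r)$.

\emph{Step 2: The comparison flow.} Let $K=(1+(M+1)^2)^{1/2}$ and $r_0=1/(8K)$, so that $y\le r\le Ky$ on $\Gamma$. Choose a cutoff $\zeta_0(r)$ that is supported in $[\sqrt m,r_0]$, equals $1$ on the zone
\[
A=\{2\sqrt m\le r\le r_0/2\},
\]
and satisfies $|r^k\zeta_0^{(k)}|\le C$ for $k\le2$. Put
\begin{align*}
\Psi^a&=\Psi^b+U_0\,\zeta_0\,r\,\big(G(\varphi,\Theta(r))-\sin\varphi\big)+\dots,\\
\mu^a&=-U_0\,\zeta_0\,\frac{W(\Theta(r))}{2r\sin\Theta(r)}+\dots,\\
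S&=U_0\,\zeta_0\,r^{-1}T^\pm(\varphi,\Theta(r))+\dots\qquad\text{in }\Omega^\pm,
\end{align*}
where the dots denote the reflected terms at the upper endpoint. Let $\ve^a=(\partial_y,-\partial_x)\Psi^a$. Then $\ve^a\in\ve^b+\VV$, and $\Psi^a=U_0\,rG(\varphi,\Theta(r))$ in $A$. Moreover,
\begin{equation}\label{eq:va}
|\ve^a|\le CU,\qquad|\nabla\ve^a|\le\frac{CU}{r+\sqrt m},\qquad\sqrt m\|\nabla\mu^a\|\le CU .
\end{equation}
Set $R=U\Lambda^{1/4}+\xi$. We claim that for $\ph\in\VV$ and $\psi\in H^1(\Omega)$
\begin{align}
\Big|\int_\Omega2\tilde\nu D\ve^a:D\ph-2\int_\Gamma\mu^a\ph\cdot\no\Big|&\le CR\|\nabla\ph\|,\label{eq:r1}\\
\Big|\int_\Gamma\psi\,\ve^a\cdot\no\Big|&\le CR\big(|\psi|_*+\sqrt m\|\nabla\psi\|\big).\label{eq:r2}
\end{align}

\emph{Step 3: Proof of \eqref{eq:r1}.} Replacing $\tilde\nu$ by $\nu(\chi)$ costs $CU\xi\|\nabla\ph\|$, by \eqref{eq:va}. Next compare $2\nu(\chi)D\ve^a$ with the trace free part of $S$. In $A$ their difference is $O(U\omega/r)$ by \eqref{eq:Theta}, except on the set between $\Gamma$ and the curve $\varphi=\Theta(r)$. There it is $O(U/r)$. Outside the two zones it is $O(U)$ in $L^2$. By \eqref{eq:omega} and \eqref{eq:sliver}, the squared $L^2$-norm of the difference is at most $CU^2\sqrt\Lambda$. Since $\Div\ph=0$, it remains to consider
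\[
\int_\Omega S:\nabla\ph=-\int_{\Omega\setminus\Gamma}\Div S\cdot\ph+\int_\Gamma(S^--S^+)\no\cdot\ph .
\]
We have $|\Div S|\le CU\omega/r^2$ in $A\setminus\Gamma$, and $|\Div S|\le CU/r^2$ in the transition annuli of $\zeta_0$. By \eqref{eq:J}, \eqref{eq:T}, and \eqref{eq:sliver}, the jump on $\Gamma$ is
\[
S^--S^+=2\mu^aI+O(U\zeta_0\,\omega/r).
\]
By \eqref{eq:Hardy} and \eqref{eq:omega}, all error terms are at most $CU\|\nabla\ph\|$. This proves \eqref{eq:r1}.

\emph{Step 4: Proof of \eqref{eq:r2}.} The function $F(y)=\Psi^a(\gamma(y),y)$ vanishes at $0$ and $1$, and $F'=\ve^a\cdot\no=O(U)$. Let $\hat\zeta(y)$ be a cutoff on the scale $\sqrt m$ that vanishes within $\sqrt m$ of the endpoints and equals $1$ at distance at least $2\sqrt m$ from them. Then $((1-\hat\zeta)F)'$ is $O(U)$ and has mean zero on each of the two end intervals. By the trace and Poincar\'e inequalities, its contribution to \eqref{eq:r2} is at most $CU\sqrt m\|\nabla\psi\|$.

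We write the remaining part, which also has mean zero, as $(\hat\zeta F)'=\eta_1+\eta_2$ with
\[
\eta_1=\hat\zeta'F+\hat\zeta\,(\partial_y\Psi^a+P\,\partial_x\Psi^a),\qquad\eta_2=\hat\zeta\,(\gamma'-P)\,\partial_x\Psi^a .
\]
We may subtract from $\psi$ the constant given by Lemma~\ref{lem:dual}. Since $|\eta_2|\le CU\xi\sqrt m$, the term $\eta_2$ is covered by Lemma~\ref{lem:dual}.3. It thus suffices to show $\|\eta_1\|_\HH^2\le CU^2\sqrt\Lambda$, for which we use \eqref{eq:Whitney}.

Let $I=(y_I/4,y_I)$ be an interval over which $\Gamma$ lies in $A$ and $\hat\zeta=1$. Let $P_I$ be the mean of $P$ on $I$, and let $\omega_I=\omega(Ky_I)$. On $I$,
\[
\eta_1=(P-P_I)\,\partial_x\Psi^a+B_I,\qquad B_I=(P_I,1)\cdot\nabla\Psi^a .
\]
Along $\Gamma$, the field $\nabla\Psi^a$ is bounded by $CU$ and has Lipschitz constant $CU/|I|$. So the first summand contributes at most $CU^2[P]_I^2$ to \eqref{eq:Whitney}.

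For the second, note that $\nabla\Psi^a=U_0(G\ee_r+\partial_\varphi G\,\ee_\varphi)+O(U\omega)$. By \eqref{eq:sliver}, both $G$ and $(P_I,1)\cdot\ee_\varphi$ are $O(\omega_I)$ on $\Gamma$. Thus $|B_I|\le CU\omega_I$. Interpolating with the Lipschitz bound gives $[B_I]_I^2\le CU^2\omega_I$.

Only boundedly many other intervals meet the support of $\hat\zeta$, apart from the mirror images of those just treated. Each contributes at most $CU^2$. Finally, $\sum[P]_I^2\le C$, and $\sum\omega_I\le C\sqrt\Lambda$ by \eqref{eq:omega}. This proves \eqref{eq:r2}.

\emph{Step 5: The error estimate.} Let $\we=\ve-\ve^a\in\VV$ and $\varpi=\mu-\mu^a$. By \eqref{eq:s1} and \eqref{eq:r1},
\begin{equation}\label{eq:err}
\int_\Omega2\tilde\nu D\we:D\ph=2\int_\Gamma\varpi\,\ph\cdot\no+\int_\Omega\ve\otimes\je:\nabla\ph+O(R\|\nabla\ph\|).
\end{equation}
Since $\|\ve\|_{H^1}\le1$, we have $\|\ve\otimes\je\|\le C(U+\|\nabla\we\|)$. Lemma~\ref{lem:dual}.1 therefore gives
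\[
|\varpi|_*\le C(\|\nabla\we\|+R).
\]
Now take $\ph=\we$ in \eqref{eq:err} and $\psi=\varpi$ in \eqref{eq:s2}, and add the results. The terms $\int_\Gamma\varpi\,\we\cdot\no$ cancel. The inertial term reduces to $\int\ve^a\otimes\je:\nabla\we=O(U\|\nabla\we\|)$, because $\Div\je=0$. For $e=\|\nabla\we\|+\sqrt m\|\nabla\varpi\|$, we obtain $e^2\le CR(e+R)$ from \eqref{eq:va}, \eqref{eq:r2}, and Korn's inequality. Hence
\[
|\varpi|_*+\sqrt m\|\nabla\varpi\|\le CR .
\]
By Lemma~\ref{lem:dual}.3 and \eqref{eq:s3}, there is $\varkappa\in\R$ such that, uniformly in $y\in[0,1]$,
\begin{equation}\label{eq:qint}
q(y)=q(0)+\varkappa y+\frac2\sigma\int_0^y\mu^a(\gamma(s),s)\,ds+O(R\sqrt\Lambda).
\end{equation}

\emph{Step 6: Integration.} On $\Gamma\cap A$, at height $s$, we have $r\sin\Theta(r)=s(1+O(\omega))$. Therefore
\[
2\mu^a=-\frac{U_0}s\Big(W(\vartheta_0(s))+O\big(\omega(r)+|\gamma'(s)-\cot\Theta(r)|\big)\Big).
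\]
On each interval $I$ from Step 4, the mean of the error term is $O(\omega_I)$. So its total contribution to \eqref{eq:qint} is $O(U\sqrt\Lambda)$. The parts of $\Gamma$ outside $A$ contribute $O(U)$. We obtain, for $0\le y\le\frac12$ and $j=0,1$, with the same $\varkappa$,
\begin{equation}\label{eq:ode}
\begin{gathered}
\cos\vartheta_j(y)=z_j(y)+\varkappa y+O(R\sqrt\Lambda),\\
z_j(y)=\cos\vartheta_j(0)-\frac{U_j}\sigma\int_{\sqrt m}^{\max(y,\sqrt m)}W(\vartheta_j(s))\,\frac{ds}s .
\end{gathered}
\end{equation}
Comparing $y=\frac14$ with $y=\frac12$ gives $|\varkappa|\le C(1+R\sqrt\Lambda)$. Since $W$ is bounded below, the choice $y=\frac12$ then gives $U\Lambda\le C(1+U\Lambda^{3/4})$. For small $m$ we conclude that
\[
U\Lambda\le C,\qquad R\sqrt\Lambda\le C\Lambda^{-1/4},\qquad|\varkappa|\le C .
\]
For $y\le1/\Lambda$ we therefore have $z_j=\cos\vartheta_j+O(\Lambda^{-1/4})$. For $\sqrt m<y\le1/\Lambda$ this implies
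\[
y\frac d{dy}\,g(\arccos z_j)=\frac{U_j}\sigma\,\frac{W(\vartheta_j)}{W(\arccos z_j)}=\frac{U_j}\sigma\big(1+O(\Lambda^{-1/4})\big).
\]
Integration gives the asserted formula. On $[1/\Lambda,\frac12]$, the function $z_j$ varies by at most $CU\log\Lambda\le C\Lambda^{-1/4}$. So \eqref{eq:ode} shows that, up to $O(\Lambda^{-1/4})$, $q$ is affine with slope $\varkappa$ on both halves of $[1/\Lambda,1-1/\Lambda]$. The two halves share the point $\frac12$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assertion 1 is contained in Lemmas~\ref{lem:flat} and~\ref{lem:energy}. Since $\eps\le m$, Lemma~\ref{lem:reduction} allows us to apply Proposition~\ref{prop:Cox} for small $m$. As $\vartheta_j(0)=\pi/2$, we get \eqref{eq:inner}. At $s=1/\Lambda$ this reads
\[
g(\vartheta_j(1/\Lambda))=U_j\Lambda/\sigma+O(\Lambda^{-1/4}).
\]
Because $|\cot\vartheta_j|\le M+1$, the angles $\theta_j$ exist for small $m$ and satisfy $\theta_j=\vartheta_j(1/\Lambda)+O(\Lambda^{-1/4})$. The last statement of the proposition now yields \eqref{eq:outer}.
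\end{proof}

\section{Existence and Nonexistence}\label{sec:4}

Theorem~\ref{thm:main} shows that $U_j\Lambda/\sigma\in(g(0),g(\pi))$ is necessary for a solution with a $\delta$-layer. We now prove the converse. Let $\delta$ be as in that theorem.

\begin{thm}\label{thm:existence}
Let $\theta_*\in(0,\pi/2)$ with $\cot\theta_*<M$. There is $m^*>0$ such that, whenever $\eps^{1-\beta}\le m\le m^*$ and
\[
g(\theta_*)\le\frac{U_j\Lambda}\sigma\le g(\pi-\theta_*),\qquad j=0,1,
\]
the system \eqref{eq:1}--\eqref{eq:4} has a solution for which $c$ is a $\delta$-layer.
\end{thm}
\begin{proof}
\emph{Step 1: A fixed point problem.} Let $\XX=\{c\in C(\overline\Omega):\int c=0\}$. Given $\ve$ and $c$, let $\mu[\ve,c]$ be the solution of \eqref{eq:w2} with mean zero, and let $\je[\ve,c]$ be the corresponding mass flux. For $\tau,t\in[0,1]$ and $(\we,c)\in\VV\times\XX$, put $\ve=\we+\tau\ve^b$. Define $\hat c\in\XX$ by
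\[
-\eps\Delta\hat c=t\mu[\ve,c]-\eps^{-1}f'(c)+\text{const.},\qquad\partial_n\hat c=0 .
\]
Then define $\hat\we\in\VV$ by requiring that for all $\ph\in\VV$
\[
\int_\Omega2\nu(\hat c)D(\hat\we+\tau\ve^b):D\ph=\int_\Omega\ve\otimes\je[\ve,\hat c]:\nabla\ph-\hat c\,\ph\cdot\nabla\mu[\ve,\hat c].
\]
Let $\mathcal K_{\tau,t}(\we,c)=(t\hat\we,\hat c)$. This is a compact homotopy: on bounded sets, $\hat c$ is bounded in $C^1$ and $\ve$ is precompact in $L^4$. Fixed points of $\mathcal K_{\tau,1}$ are solutions with wall speeds $\tau U_j$. We consider the open sets
\[
\OO=\{c\in\XX:\dist(c,\mathcal T)<\delta\},\qquad\mathcal U=\{\|\we\|_{H^1}<2\}\times\OO .
\]

\emph{Step 2: No fixed points on the boundary.} For small $m$ we have $U\le U_*$, so Theorem~\ref{thm:main} applies to every fixed point of $\mathcal K_{\tau,1}$ in $\overline{\mathcal U}$. By \eqref{eq:inner} and \eqref{eq:outer},
\[
|\gamma'|\le\cot\theta_*+C\Lambda^{-1/4}<M .
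\]
Hence $\tanh(d_\gamma/\eps)\in\mathcal T$ and $\dist(c,\mathcal T)\le C\sqrt\eps<\delta$. Also $\|\we\|_{H^1}<2$. So the fixed point lies in $\mathcal U$.

If $(\we,c)$ is a fixed point of $\mathcal K_{0,t}$, then testing with $\we$ gives
\[
t\int_\Omega2\nu(c)|D\hat\we|^2+m\|\nabla\mu[\we,c]\|^2=0 .
\]
Thus $\we=0$ and $\mu[\we,c]=0$, and the fixed points do not depend on $t$. Let $\Phi(c)$ denote $\hat c$ for $t=0$. By homotopy invariance,
\[
\deg(I-\mathcal K_{1,1},\mathcal U)=\deg(I-\mathcal K_{0,0},\mathcal U)=\deg(I-\Phi,\OO).
\]
We will show that this number is odd.

\emph{Step 3: Reduction to one dimension.} Let $\OO'$ be the set of all $c\in\XX$ such that
\[
\big\|c-\tanh\big((x-\gamma_1(y))/\eps\big)\big\|_\infty<\delta'
\]
for some $\gamma_1$ with $|\gamma_1|\le1$ and Lipschitz constant at most $\delta'$. We fix $\delta'>0$, independent of $\eps$, so small that $\overline{\OO'}\subset\OO$. By Theorem~\ref{thm:main} with $U=0$, the fixed points of $\Phi$ in $\overline\OO$ have $|\gamma'|\le C\Lambda^{-1/4}$. For small $m$ they therefore lie in $\OO'$, and we may replace $\OO$ by $\OO'$.

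Extend functions evenly and periodically in $y$. Let $\XX_k\subset\XX$ consist of those that are even about all lines $y\in2^{-k}\mathbb Z$, so that $\XX_0=\XX$. The reflection $S_k$ about $y=2^{-k-1}$ acts on $\XX_k$, commutes with $\Phi$, and has fixed space $\XX_{k+1}$. It preserves $\OO'\cap\XX_k$, since for $c\in\XX_k$ the function $\gamma_1$ can be replaced by the even periodic extension of its restriction to $[0,2^{-k}]$. By \eqref{eq:mod2}, the parity of the degree on $\OO'\cap\XX_k$ is independent of $k$.

Let $\Pi$ be the average in $y$, and let $\XX_\infty=\Pi\XX$. Since $\Phi(\overline{\OO'})$ is bounded in $C^1$, we have $\|\Phi-\Pi\Phi\|_\infty\le C(\eps)2^{-k}$ on $\overline{\OO'}\cap\XX_k$. On the other hand, $\|c-\Phi(c)\|_\infty$ is bounded away from zero on $\partial\OO'$. For large $k$ we may thus replace $\Phi$ by $\Pi\Phi$, and then restrict to $\XX_\infty$ by the reduction property of the degree. Finally, we apply \eqref{eq:mod2} to the involution $c(x)\mapsto-c(-x)$, which restricts us to odd functions of $x$.

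\emph{Step 4: The one-dimensional problem.} An odd fixed point in $\OO'\cap\XX_\infty$ has exactly one zero by Lemma~\ref{lem:flat}. It therefore solves
\[
-\eps^2c''+f'(c)=0,\qquad c>0\text{ in }(0,L],\qquad c(0)=c'(L)=0 .
\]
The function $f'(c)/c$ is strictly increasing for $c>0$, so there is at most one solution, by the argument of Brezis and Oswald~\cite{BO}. For small $\eps$ a solution is obtained by minimizing the energy. It takes values in $[0,1)$ and is uniformly close to $\tanh(x/\eps)$, so it belongs to $\OO'$.

The operator $-\eps^2\partial_x^2+f'(c)/c$, with the above boundary conditions, has the positive null function $c$. Since $f''(c)>f'(c)/c$, the linearized operator is positive definite. The fixed point is thus nondegenerate and has index $\pm1$. Hence $\deg(I-\mathcal K_{1,1},\mathcal U)$ is odd, and a solution exists.
\end{proof}

We can now state the sharp interface limit announced in the introduction.

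\begin{cor}\label{cor:limit}
Let $m=\eps^\alpha$ with $0<\alpha<1$, and take $\beta=1-\alpha$. Suppose that the wall speeds satisfy $U_j|\log\eps|\to u_j\in\R$ as $\eps\to0$, and put $\lambda_j=\alpha u_j/(2\sigma)$.
\begin{enumerate}
\item Suppose that $\lambda_j=g(\theta_j)$ with $\theta_j\in(0,\pi)$, and let $M>\max_j|\cot\theta_j|$. Then solutions with a $\delta$-layer exist for all small $\eps$. Every family of such solutions satisfies
\[
\ve_\eps\to0\ \text{ in }H^1(\Omega)^2,\qquad c_\eps\to\operatorname{sign}(x-\gamma(y))\ \text{ in }L^2(\Omega).
\]
Here $\gamma$ describes the circular arc or line segment with $\int_0^1\gamma=0$ that meets the walls at the angles $\theta_0$ and $\theta_1$. The zero sets of $c_\eps$ converge to it uniformly, and in $C^1$ away from the walls.
\item Suppose that $\lambda_j\notin(g(0),g(\pi))$ for some $j$. Then, for any $M$ and $L$ as in Assumption~\ref{ass}, there is no solution with a $\delta$-layer for small $\eps$. The same is true if the wall speeds are independent of $\eps$ and $0<U\le U_*$.
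\end{enumerate}
\end{cor}
\begin{proof}
We have $\Lambda=\frac\alpha2|\log\eps|$, so $U_j\Lambda/\sigma\to\lambda_j$. Existence follows from Theorem~\ref{thm:existence}. By \eqref{eq:outer}, $q_\eps$ converges to $(1-y)\cos\theta_0-y\cos\theta_1$, locally uniformly in $(0,1)$. Together with $|\gamma_\eps'|\le M+1$, $\int c_\eps=0$, and Theorem~\ref{thm:main}.1, this gives the convergence. The second part follows from Theorem~\ref{thm:main}.3, which confines $U_j\Lambda/\sigma$ to a compact subset of $(g(0),g(\pi))$.
\end{proof}

\begin{rem}
One may also keep a small mobility $m$ fixed and let $\eps\to0$ in Theorem~\ref{thm:existence}, as proposed in \cite{YZF}. Then $\ve_\eps$ and $\mu_\eps$ are bounded in $H^1(\Omega)$, and $\tilde q_\eps$ is bounded in $H^1(0,1)$. So a subsequence of $\gamma_\eps$ converges in $C^1([0,1])$, and the defect in Lemma~\ref{lem:reduction} tends to zero. The limit is a steady weak solution of the Navier--Stokes/Mullins--Sekerka system whose contact points move relative to no-slip walls. It satisfies \eqref{eq:inner} and \eqref{eq:outer}.
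\end{rem}

\end{document}
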